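\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\gap}{\operatorname{gap}}

\begin{document}

\begin{center}
{\Large\bf The local fields of conformal loop ensembles}

\vspace{0.5cm}
Claude. Autonomous unpublished manuscript
\end{center}

\noindent
We study the scaling fields generated by the local observables of the nested conformal loop ensemble CLE$_\kappa$, for $8/3<\kappa\le4$. We prove that every bounded measurable function of the configuration in a small disc has an asymptotic expansion, to all orders in the radius, in a discrete family of local fields. The expansion holds in correlation with any bounded observable supported away from the disc, with an error uniform in both observables. The only possible weights are those of the degenerate Virasoro primaries $\phi_{2j+1,1}$ at central charge $(6-\kappa)(3\kappa-8)/(2\kappa)$ and of their descendants, with multiplicities at most those of Verma modules. For irrational $\kappa$, all these primaries occur and there are no logarithms. It follows that for $\kappa<4$ the ensemble forgets its boundary, in total variation, exactly with the thermal exponent $\kappa-2$ predicted by Nienhuis. It also follows that the stress-energy tensor is, up to normalization, the only field of weight $(2,0)$.

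\tableofcontents

\section{Introduction}

Conformal field theory (CFT) describes a critical model by a list of local fields. Behind this description is a strong hypothesis: inside correlation functions, any quantity measured in a small region can be replaced, to any given precision, by finitely many fields from the list, each multiplied by a power of the size of the region. The operator product expansion is a special case. In two dimensions the list is organized by the Virasoro algebra \cite{BPZ}. For the $O(n)$ loop models it was predicted by Coulomb gas methods \cite{Ni,DSZ}.

Conformal loop ensembles (CLE) \cite{Sh,SW} describe the same critical points by probability measures on collections of loops. A small disc then carries an infinite-dimensional space of observables, and nothing in the definition suggests a discrete list of fields. Doyon \cite{Do}, extending \cite{DRC}, obtained the stress-energy tensor from one particular family of local events, under several unproven hypotheses. He also raised the general problem of saying what the local fields of CLE are, and which CFT fields can be obtained from random variables.

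Much is now known about particular observables. This includes conformal radii and nesting \cite{SSW,MWW}, moduli of loops \cite{ARS}, three-point functions \cite{ACSW1} and two-point functions in the disc \cite{JSW,CJSW}. A Virasoro action has been constructed for the SLE loop measure \cite{BJ}. For $\kappa>4$, a mixing exponent associated with the parity of the nesting level was computed in \cite{LWZ}. Each of these works starts from an observable chosen for its solvability. Descriptions of whole spaces of local fields exist for free lattice models \cite{HKV,ABK}, but as far as we know there has been none for CLE.

In the present paper we prove the expansion hypothesis for all bounded local observables of CLE in the dilute regime, and we identify the fields that can appear. The proof has two parts. First, dilations act on conditional expectations of local observables, and we show that this action has a discrete spectrum. Second, we show that an eigenfunction is determined by its one-point function in simply connected domains. This reduces the computation of the spectrum to a one-dimensional diffusion.

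Our main tool is the theory of partially explored CLE of Ambrosio, Miller and Yuan \cite{AMY}. The use of quasi-compactness is modelled on the theory of transfer operators. The relation between radial SLE and Dyson's Brownian motion is due to Cardy \cite{Ca}, and was developed by Healey and Lawler \cite{HL}. The one-dimensional diffusion is that of Schramm, Sheffield and Wilson \cite{SSW}. The representation of descendants by polynomials in the coefficients of a conformal map goes back, in SLE, to Bauer and Bernard \cite{BB}.

Section \ref{sres} gives the definitions and the main results. Section \ref{scle} states the facts about CLE that we use, and Section \ref{sest} proves two estimates on explorations. We construct the expansion in Section \ref{sexp} and determine its spectrum in Section \ref{sspec}. Section \ref{socc} deals with the occurrence of the primaries, the energy field and the stress-energy tensor. Section \ref{sdisc} discusses the results and what remains open.

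\section{General description and main results}\label{sres}

\subsection{Local observables and boundary conditions}

Fix $\kappa\in(8/3,4]$, and write $B_R=\{|z|<R\}$ and $\D=B_1$. A configuration $\Gamma$ is a collection of disjoint simple curves: loops, and possibly chords joining boundary points. For an open set $W$, let $\Gamma|_W$ be the set of connected components of the sets $\gamma\cap W$, $\gamma\in\Gamma$. An {\em observable supported in $W$} is a bounded Borel function of $\Gamma|_W$, and $\|\cdot\|$ is its supremum norm. The observables supported in $B_\ep$ form a space $\cO_\ep$, and the {\em local observables} are the elements of $\bigcup_\ep\cO_\ep$. We put $X_\lambda(\Gamma)=X(\Gamma/\lambda)$ for $\lambda\in\C^*$. We also put $(X\circ g)(\Gamma)=X(g(\Gamma))$ if $g$ is conformal near $0$, $g(0)=0$, and the support of $X$ is small enough.

This notion of support is stricter than that of \cite{Do}, where an observable may follow a loop out of the disc. It covers all bounded functions of the loops contained in the disc, and in particular the events used in \cite{Do} to build the stress-energy tensor.

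A {\em state} $\sigma$ consists of a simply connected domain $D\ne\C$ containing $0$, $2k$ distinct prime ends of $D$ (with $k\ge0$), and a planar pairing $\beta$ of these points, thought of as drawn outside $D$. We denote by $P_\sigma$ the multichordal CLE$_\kappa$ of \cite{AMY}, and by $\E_\sigma$ its expectation. It consists of $k$ disjoint chords joining the marked points, and of independent nested CLEs in their complement. For $k=0$ it is the nested CLE in $D$, and we write $\sigma=D$. The set of states with at most $K$ chords is $\cS_K$. Let
\[
 f:\D\to D,\qquad f(z)=r\,(z+b_2z^2+b_3z^3+\cdots),\qquad r=r(\sigma)>0,
\]
be the uniformizing map, and let $f(e^{i\theta_1}),\dots,f(e^{i\theta_{2k}})$ be the marked points. States converge if $f$ converges locally uniformly, $\theta$ converges, and $k$ and $\beta$ are fixed.

A field at the origin will be represented by its expectation $\Phi(\sigma)$ in every state. A function $\Phi$ has {\em weight} $(h,\bar h)$, with $h-\bar h\in\Z$, if it lies in a finite-dimensional space on which each map $\Phi\mapsto\Phi(\lambda\,\cdot)$ acts with the single eigenvalue $\lambda^{-h}\bar\lambda^{-\bar h}$. Jordan blocks are allowed. Its {\em dimension} is $\Delta=h+\bar h$ and its {\em spin} is $h-\bar h$. It is {\em primary} if
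\[
 \Phi(g\sigma)=g'(0)^{-h}\,\overline{g'(0)}^{\,-\bar h}\,\Phi(\sigma)
\]
for every conformal map $g$ on $D$ fixing $0$. Set
\begin{equation}\label{hj}
 h_j=\frac{j\,((j+1)\kappa-4)}{4}\quad(j=0,1,2,\dots),\qquad
 \Sigma=\{2h_j+m:\ j,m=0,1,2,\dots\}.
\end{equation}
The number $h_j$ is the Kac weight $h_{2j+1,1}$ at the central charge $c=(6-\kappa)(3\kappa-8)/(2\kappa)$.

\subsection{Results}

\subsubsection{Main result 1: the expansion}

\begin{theorem}\label{t1}
There is a space $\cF=\bigoplus\cF_{h,\bar h}$ of continuous functions on states, graded by weight, with the following properties. All dimensions lie in $\Sigma$, and the sum $\cF_{<A}$ of the weight spaces of dimension less than $A$ is finite-dimensional. For each $A>0$ not in $\Sigma$ there is a linear map $\Pi_A$ from the local observables onto $\cF_{<A}$, with $(\Pi_AX_\lambda)(\sigma)=(\Pi_AX)(\sigma/\lambda)$. There are bilinear forms $\langle\Phi\,Y\rangle_\sigma$, with $\langle\Phi\cdot1\rangle_\sigma=\Phi(\sigma)$, such that
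\begin{equation}\label{main}
 \big|\E_\sigma[XY]-\langle(\Pi_AX)\,Y\rangle_\sigma\big|\le C\,(\ep/R)^A\,\|X\|\,\|Y\|
\end{equation}
whenever $B_\ep\subset B_R\subset D$, $X\in\cO_\ep$, and $Y$ is supported in $D\setminus\overline{B_R}$. The constant $C$ depends only on $\kappa$, $A$ and the number of chords.
\end{theorem}

We call the elements of $\cF$ the {\em local fields}. For a fixed local observable $X$, the theorem gives fields $\Phi_{\Delta,i}$, depending on $X$ only, such that
\[
 \E_\sigma[X_\ep Y]=\sum_{\Delta\in\Sigma,\ \Delta<A}\ \sum_i\ep^{\Delta}(\log\ep)^i\,\langle\Phi_{\Delta,i}\,Y\rangle_\sigma+O(\ep^A),
\]
where the sums are finite. A product of local observables is again a local observable, so this includes their operator product expansion.

\subsubsection{Main result 2: the operator content}

Let $\mathsf p(m)$ be the number of partitions of $m$, set to zero unless $m$ is a non-negative integer.

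\begin{theorem}\label{t2}
\begin{enumerate}
\item[(a)] A local field is determined by its values $\Phi(D)$ on states without chords. These are finite sums of terms $r^{-\Delta}(\log r)^i$ times a polynomial in the $b_n$ and $\bar b_n$.
\item[(b)] Every primary local field is a multiple of a field $\Phi_j$ of weight $(h_j,h_j)$ with $\Phi_j(D)=r^{-2h_j}$, for some $j$. Moreover
\[
 \dim\cF_{h,\bar h}\le\sum_{j\ge0}\mathsf p(h-h_j)\,\mathsf p(\bar h-h_j).
\]
\item[(c)] If $\kappa$ is irrational, then $\Phi_j$ exists for every $j$, and no logarithm occurs.
\end{enumerate}
\end{theorem}

\subsubsection{Main result 3: the energy and the stress-energy tensor}

Let $P_\C$ be the nested CLE in the whole plane. It is the local limit of the CLE in large discs, and it is M\"obius invariant \cite{KW}.

\begin{theorem}\label{t3}
\begin{enumerate}
\item[(a)] Let $\kappa<4$. The energy field $\Phi_1$, of dimension $\kappa-2$, exists. There is $C_\kappa>0$ such that the total variation distance between the laws of $\Gamma|_{B_\ep}$ under $P_D$ and under $P_\C$ is
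\[
 (C_\kappa+o(1))\,(\ep/r(D))^{\kappa-2}
\]
as $\ep/r(D)\to0$, uniformly in $D$.
\item[(b)] Let $\kappa\le4$. The space $\cF_{2,0}$ is one-dimensional. It is spanned by a field $T$, which can be normalized so that $g'(0)^2\,T(g\sigma)+\frac c{12}\{g,0\}=T(\sigma)$, where $\{g,0\}$ is the Schwarzian derivative. For every local observable $X$ there is a number $t(X)$, not always zero, such that for all $\sigma$ and $Y$ as in Theorem \ref{t1},
\[
 \lim_{\ep\to0}\frac1{2\pi\ep^2}\int_0^{2\pi}d\vartheta\,e^{-2i\vartheta}\,\E_\sigma[X_{\ep e^{i\vartheta}}\,Y]=t(X)\,\langle T\,Y\rangle_\sigma .
\]
\end{enumerate}
\end{theorem}

The exponent in (a) is the thermal exponent $2-1/\nu$ of the dilute $O(n)$ model, with Nienhuis's value $\nu=1/(4-\kappa)$ \cite{Ni}. Part (b) shows that the ellipses of \cite{Do} may be replaced by any local observable with $t(X)\ne0$. Finally, the fields have correlation functions of all orders.

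\begin{corol}\label{cor}
Let $z_1,\dots,z_n\in D$ be distinct, let $\Psi_1,\dots,\Psi_n\in\cF$, and let $a_i$ exceed the dimensions occurring in $\Psi_i$. Let $A>\sum a_i$, $A\notin\Sigma$. There are $O^i_\ep\in\cO_\ep$ with $\Pi_AO^i_\ep=\Psi_i$ and $\|O^i_\ep\|=O(\ep^{-a_i})$. For any such choice, the limit
\[
 \Big\langle\prod_i\Psi_i(z_i)\Big\rangle_\sigma=\lim_{\ep\to0}\E_\sigma\Big[\prod_iO^i_\ep(\Gamma-z_i)\Big]
\]
exists and is independent of the choice. For primary fields it is conformally covariant with the weights \eqref{hj}.
\end{corol}

\section{Conformal loop ensembles with chords}\label{scle}

\subsection{Explorations}

An {\em exploration} reveals part of the configuration and leaves a random state $\sigma'$, with domain $D'\subset D$, such that the conditional law of the rest is $P_{\sigma'}$. Everything outside $D'$ counts as revealed. Put $F_X(\sigma)=\E_\sigma[X]$. If $D'$ always contains the support of $X$, then
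\begin{equation}\label{mart}
 F_X(\sigma)=\E_\sigma[F_X(\sigma')].
\end{equation}
By Koebe's theorem, $D'\supset B_\ep$ as soon as $r(\sigma')\ge4\ep$.

We write $N=2k$ and $s_{il}=|\sin((\theta_i-\theta_l)/2)|$. The angles are taken in the chamber $\theta_1<\dots<\theta_N<\theta_1+2\pi$. We use the following known results.

\medskip\noindent
{\bf (P1) Chords} \cite[Theorem 1.6]{AMY}. The law $P_\sigma$ is conformally invariant. The chords realize each planar pairing $\alpha$ with a probability $p_\alpha(\theta)$ that is positive and continuous. Given $\alpha$, they form the multiple SLE$_\kappa$ with that pairing.

The latter is generated by a pure partition function $Z_\alpha$ \cite{Du,PW}. In radial coordinates this means the following. If the strand from the $j$th point is grown by capacity seen from $0$, the angles have generator
\begin{equation}\label{gen}
 \cA_j=\frac\kappa2\p_j^2+\kappa(\p_j\log Z)\,\p_j+\sum_{i\ne j}\cot\frac{\theta_i-\theta_j}2\,\p_i
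\end{equation}
with $Z=Z_\alpha$. The function $Z$ is positive, smooth and rotation invariant. It satisfies $Z\le C\prod_{i<l}s_{il}^{1-6/\kappa}$ and
\begin{equation}\label{bpz}
 \Big[\frac\kappa2\p_j^2+\sum_{i\ne j}\Big(\cot\frac{\theta_i-\theta_j}2\,\p_i-\frac{6-\kappa}{4\kappa\,s_{ij}^2}\Big)\Big]Z=\frac{(6-\kappa)(\kappa-2)}{8\kappa}\,Z .
\end{equation}

\medskip\noindent
{\bf (P2) Growth of a strand} \cite[Theorem 1.6]{AMY}. Following the chord from a marked point up to a stopping time is an exploration.

\medskip\noindent
{\bf (P3) Partial exploration} \cite[Sections 1.2.2 and 6]{AMY}. Let $0\in U\subset V\subset D$ be simply connected domains, with $f^{-1}(U)$ at positive distance from $f^{-1}(D\setminus V)$. Reveal all maximal arcs of loops and chords that avoid $U$ and meet $D\setminus V$. This is an exploration. We denote the resulting state by $\sigma^{V,U}$. Its domain contains $U$, and its exterior pairing is induced by $\beta$ and the revealed arcs. (The regions cut off from $U$ contain independent CLEs, by restriction and nesting, so they may be revealed too.) If $V\Subset D$ and $\sigma_n\to\sigma$, then the law of $\sigma_n^{V,U}$ converges to that of $\sigma^{V,U}$ in total variation.

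\medskip\noindent
{\bf (P4) The SLE$_\kappa(\kappa-6)$ exploration} \cite{Sh,SSW,SW,WW}, \cite[Proposition 1.10]{AMY}. From a state without chords, radial SLE$_\kappa(\kappa-6)$ aimed at $0$, restarted inside each loop that it closes around $0$, is an exploration. At time $t$ it leaves a state in $\cS_1$ of conformal radius $e^{-t}r(\sigma)$. Let $\vartheta_t$ be the angle between the two marked points, with $\vartheta_t=0$ if there are none. Up to the identification of $\vartheta$ with $2\pi-\vartheta$, it is the instantaneously reflected diffusion on $[0,2\pi]$ with generator
\begin{equation}\label{ssw}
 \frac\kappa2\p_\vartheta^2+\frac{\kappa-4}2\cot\frac\vartheta2\,\p_\vartheta .
\end{equation}

\subsection{Growing all strands}

\begin{lemma}\label{lZ}
Under $P_\sigma$, the growth of the $j$th strand has generator \eqref{gen} with $Z=\sum_\alpha m_\alpha Z_\alpha$, where the constants $m_\alpha>0$ depend only on $\beta$.
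\end{lemma}

\begin{proof}
Grow the $j$th strand for a short time. By (P2), the conditional probability of $\alpha$ is $p_\alpha(\theta_t)$. By (P1) and Girsanov's theorem, the laws of the strand given $\alpha$ and given $\alpha'$ have a relative density proportional to $(Z_\alpha/Z_{\alpha'})(\theta_t)$. Bayes' formula then shows that $p_\alpha Z_{\alpha'}/(p_{\alpha'}Z_\alpha)$ is almost surely constant along $\theta_t$.

With positive probability, $\theta_j$ moves in an arbitrarily short time close to any given position between its neighbours, while the other angles hardly move. By continuity the ratio does not depend on $\theta_j$. As $j$ is arbitrary, the ratio is constant. Thus $p_\alpha=m_\alpha Z_\alpha/Z$, and the drift is $\kappa\sum_\alpha p_\alpha\p_j\log Z_\alpha=\kappa\,\p_j\log Z$.
\end{proof}

The values of the $m_\alpha$ play no role below. The function $Z$ inherits \eqref{bpz} and the bound preceding it.

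We grow all $N$ strands simultaneously, each at rate $1/N$, so that $r(\sigma_t)=e^{-t}r(\sigma)$. This is the usual common parametrization \cite{Du,HL}. It is a limit of alternating uses of (P2), and it is again an exploration. The angles have generator $\cA=N^{-1}\sum_j\cA_j$ until they leave the chamber. This happens at the first time $\zeta$ at which two strands meet, and the state $\sigma_\zeta$ has fewer chords than $\sigma$.

The {\em radial exploration} repeats this growth until no chord is left, and then uses (P4). It decreases $r$ continuously to $0$, and it stays in $\cS_K$ if $K\ge1$.

Let $W=\prod_{i<l}s_{il}^{2/\kappa}$. Using $\cot a\cot b+\cot b\cot c+\cot c\cot a=1$ for $a+b+c=0$, one finds that the operator in \eqref{bpz} multiplies $W$ by $(1-N^2)/(2\kappa)$. Hence $G=W/Z$ satisfies
\[
 \cA G=-x_kG,\qquad x_k=\frac{16k^2-(4-\kappa)^2}{8\kappa}.
\]
The $G$-transform of $\cA$ is the circular Dyson Brownian motion
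\begin{equation}\label{dyson}
 \cA^*=\frac1N\sum_j\Big(\frac\kappa2\p_j^2+2\sum_{i\ne j}\cot\frac{\theta_j-\theta_i}2\,\p_j\Big).
\end{equation}
It is reversible for the density $\prod_{i<l}s_{il}^{8/\kappa}$, and it never leaves the chamber. Writing $\E^*$ for its expectation, Girsanov's theorem gives, for $\varphi\ge0$,
\begin{equation}\label{girs}
 \E_\sigma[\varphi(\theta_t);\,\zeta>t]=e^{-x_kt}\,G(\theta_0)\,\E^*[(\varphi/G)(\theta_t)].
\end{equation}

\section{Two estimates on explorations}\label{sest}

Let $\gap(\sigma)=\min_{i<l}s_{il}$, with $\gap(\sigma)=1$ if there is no chord. The first estimate says that many chords do not survive for long, and that marked points separate quickly. It is uniform in the initial positions.

\begin{lemma}\label{lgrow}
For each $k\ge1$ there is $C$ such that, for every state $\sigma$ with $k$ chords:
\begin{enumerate}
\item[(a)] $P_\sigma(\zeta>t)\le Ce^{-x_kt}$ for all $t\geq 0$.
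\item[(b)] For every $\delta>0$, growing the strands for a random time at most $2k$ leaves a state with $\gap\ge\delta$, with probability at least $1-C\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda_q=\prod_{i<l}s_{il}^{-q}$, $\Xi=\sum_{i<l}s_{il}^{-2}$ and $q_0=8/\kappa-1\ge1$. The cotangent identity gives
\[
 N\cA^*\Lambda_q=\Big(\frac{\kappa q}4\,(q-q_0)\,\Xi+{\rm const}\Big)\Lambda_q .
\]
Take $q=q_0-N^{-2}$. Since $\Xi\ge\gap^{-2}$, we have $\Xi\ge\Lambda_q^\gamma$ with $\gamma=2/(qN^2)$. Let $\ell=1+1/\gamma$. By Young's inequality there are $c_1,C>0$ such that, for $0\le t\le2$,
\[
 (\p_t+\cA^*)(t^\ell\Lambda_q)\le C-c_1t^\ell\,\Xi\Lambda_q .
\]
It\^o's formula and localization bound $\E^*\int_1^2(\Xi\Lambda_q)(\theta_u)\,du$ uniformly in $\theta_0$. By the Markov property,
\begin{equation}\label{lyap}
 \int_t^{t+1}\E^*[(\Xi\Lambda_q)(\theta_u)]\,du\le C\qquad(t\ge1).
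\end{equation}

Next we show that $G$ is bounded. Since $\Lambda_q\ge1$, \eqref{lyap} gives a time $u\in[1,2]$ at which $\gap(\theta_u)$ exceeds a fixed constant with probability at least $1/2$. On that event $1/G$ is bounded below. The left side of \eqref{girs} with $\varphi=1$ is at most $1$, so $G(\theta_0)\le C$.

Finally, the bound on $Z$ gives
\[
 1/G\le C\Lambda_{q_0}\le C\,\gap^{-1}\Lambda_q\le C\,\gap\cdot\Xi\Lambda_q .
\]
With \eqref{girs} and \eqref{lyap}, this yields for $t\ge1$
\[
 \int_t^{t+1}P_\sigma\big(\zeta>u,\ \gap(\theta_u)<\delta\big)\,du\le C\delta\,e^{-x_kt}.
\]
Taking $\delta=2$ proves (a). Taking $t=1$ bounds by $C\delta$ the probability that $\zeta>2$ and $\gap<\delta$ throughout $[1,2]$. For (b), stop at the first time in $[1,2]$ with $\gap\ge\delta$, or at time $2$ if there is none. If $\zeta$ comes first, start again from $\sigma_\zeta$, which has fewer chords. There are at most $k$ rounds.
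\end{proof}

A partial exploration can create any number of chords. The second estimate shows that it can be interrupted when the first extra chord appears.

\begin{lemma}\label{lfirst}
Let $\sigma$ have $k$ chords, and assume one of the following:
\begin{enumerate}
\item[(i)] $U\Subset V\Subset D$ are Jordan domains containing $0$;
\item[(ii)] $D=\D$, $U=\D\setminus\{|z-y|\le d\}$ and $V=\D\setminus[(1-d/2)y,y]$, where $|y|=1$, $d<1/2$, and no marked point is within distance $d$ of $y$.
\end{enumerate}
Let $E$ be the event that $\sigma^{V,U}$ has more than $k$ chords. For each $\eta>0$ there is an exploration ending at a state $\sigma'=\sigma^{V',U}$, for a random $V'\supset V$, with the following properties. Off $E$ we have $V'=V$. On $E$, the state $\sigma'$ has exactly $k+1$ chords, except on an event of probability less than $\eta$. Moreover, in case (i), $P_\sigma(E)$ decreases to $0$ as $V$ increases to $D$ with $U$ fixed.
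\end{lemma}

\begin{proof}
Call a {\em crossing} a maximal arc that avoids $U$, has both ends on $\p U\cap D$, and meets $D\setminus V$. The curves are simple, disjoint and locally finite. So there are finitely many crossings, and their intersections with $D\setminus V$ are disjoint compact subsets of $D$. Each revealed crossing contributes two marked points. The other marked points come from the original ones. There are at most $2k$ of them, and their number does not change as $V$ varies. In case (i) no crossing is left once $V$ is large enough, which proves the last assertion.

Choose deterministic simply connected domains $V_0\supset V_1\supset\dots\supset V_m=V$ as follows. In case (i), take a Jordan domain $V_0\Subset D$ so large that, with probability more than $1-\eta/2$, no crossing meets $D\setminus V_0$. Then remove the cells of a fine polar grid of the annulus $V_0\setminus V$ one at a time. In case (ii), take $V_0=\D$ and lengthen the slit in small steps. If the steps are small enough, then with probability more than $1-\eta/2$ no set $V_i\setminus V_{i+1}$ meets two crossings.

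The explorations (P3) for $(V_i,U)$ generate an increasing sequence of $\sigma$-algebras. Stop at the first $i$ for which $\sigma^{V_i,U}$ has more than $k$ chords, or at $i=m$ if there is none.
\end{proof}

\section{The expansion}\label{sexp}

\subsection{The dilation semigroup}

Fix $K\ge2$. Let $\cH$ be the closure of $\{F_X:X\in\cO_{1/4}\}$ in the Banach space of bounded functions on $\{\sigma\in\cS_K:r(\sigma)\ge1\}$. The operators $S_tF(\sigma)=F(e^t\sigma)$, $t\ge0$, form a contraction semigroup on $\cH$, because $S_tF_X=F_{X_{e^{-t}}}$. If $r(\sigma)\ge9$, then $D\supset\overline{B_2}$. Applying \eqref{mart} and (P3) with $U=B_1$ and $V=B_2$, we see that every $F\in\cH$ is continuous on $\{r\ge9\}$.

\begin{propo}\label{pqc}
The essential spectral radius of $S_1$ on $\cH$ is at most $e^{-x_K}$.
\end{propo}

\begin{proof}
We first show that the unit ball of $\cH$ is equicontinuous at each $\sigma\in\cS_{K-1}$ with $r(\sigma)\ge9$. Let $\sigma$ have $k$ chords, let $U=B_1$, and let $\delta>0$. By Lemma \ref{lfirst}, choose $V\Subset D$ with $P_\sigma(E)<\delta$. By (P3), for all $\tau$ in a neighbourhood of $\sigma$, the laws of $\tau^{V,U}$ and $\sigma^{V,U}$ are within $\delta$ in total variation. In particular $P_\tau(E)<2\delta$.

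Apply \eqref{mart} to the exploration of Lemma \ref{lfirst} started from $\tau$. Except with probability $\eta$, the final state lies in $\cS_K$ and has $r\ge1$. The exceptional event contributes at most $\eta\|X\|$, and we let $\eta\to0$. For $F=F_X$, and hence for all $F\in\cH$, we obtain
\[
 \big|F(\tau)-\E_\tau[F(\tau^{V,U});E^c]\big|\le2\delta\,\|F\|_\cH .
\]
The same holds at $\sigma$. Therefore $|F(\tau)-F(\sigma)|\le6\delta\|F\|_\cH$, which is the claimed equicontinuity. The set
\[
 \cC_\delta=\{\sigma\in\cS_{K-1}:\ 9\le r(\sigma)\le9e^{2K},\ \gap(\sigma)\ge\delta\}
\]
is compact. By the Arzel\`a--Ascoli theorem, restriction from $\cH$ to $\cC_\delta$ is a compact operator.

Now let $t$ be large and let $\sigma\in\cS_K$ have $r(\sigma)\ge e^t$. Run the radial exploration until $r=9e^{2K}$. By Lemma \ref{lgrow}(a), $K$ chords remain with probability at most $Ce^{-x_Kt}$. If fewer remain, continue with Lemma \ref{lgrow}(b). For the final state $\sigma'$, \eqref{mart} gives
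\[
 \big|F(\sigma)-\E_\sigma[F(\sigma');\,\sigma'\in\cC_\delta]\big|\le C\,(e^{-x_Kt}+\delta)\,\|F\|_\cH .
\]
Take $\delta=e^{-x_Kt}$. It follows that the image of the unit ball under $S_t$ is covered by finitely many balls of radius $Ce^{-x_Kt}$. The proposition follows from Nussbaum's formula \cite{Nu}: the essential spectral radius of $S_1$ is the limit of the $n$th root of the measure of non-compactness of $S_n$.
\end{proof}

Fix $0<A<x_K$ such that $S_1$ has no eigenvalue of modulus $e^{-A}$. Let $\Pi$ be the spectral projection of $S_1$ for $\{|\lambda|>e^{-A}\}$, and let $\cE=\Pi\cH$. Then $\cE$ is finite-dimensional, and $\|S_t(1-\Pi)\|\le Ce^{-At}$.

On $\cE$ each $S_t$ is invertible. So elements of $\cE$ are determined by their values on $\{r\ge9\}$, where they are continuous. Hence $t\mapsto S_t|_\cE$ is continuous, and $S_t=e^{-tH}$ on $\cE$ for a matrix $H$ whose eigenvalues have real part less than $A$. We extend each $\Phi\in\cE$ to all of $\cS_K$ by requiring $\Phi(e^t\sigma)=(e^{-tH}\Phi)(\sigma)$ for all real $t$.

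On every set $\{r\ge r_0\}$, such a $\Phi$ is a uniform limit of functions $F_X$ with $X\in\cO_{r_0/4}$. Therefore $\Phi$ is continuous on $\cS_K$. It also satisfies \eqref{mart} for the radial exploration run for a bounded time. Rotations commute with $S_t$, so $\cE$ is a direct sum of weight spaces, whose weights may for now be complex.

Put $\Pi X=\Pi F_X$ for $X\in\cO_{1/4}$, and extend $\Pi$ to all local observables by $(\Pi X_\lambda)(\sigma)=(\Pi X)(\sigma/\lambda)$. Then for $X\in\cO_\ep$ and $\sigma\in\cS_K$ with $r(\sigma)\ge4\ep$,
\begin{equation}\label{one}
 |F_X(\sigma)-(\Pi X)(\sigma)|\le C\,\|X\|\,(\ep/r(\sigma))^A .
\end{equation}
The $F_X$ are dense and $\cE$ is finite-dimensional, so $\Pi$ maps $\cO_1$ onto $\cE$. Choose a linear right inverse $\iota:\cE\to\cO_1$, and put $\iota_\ep\Phi=(\iota(\Phi(\ep\,\cdot)))_\ep$. For $\ep\le1$,
\begin{equation}\label{iota}
 \iota_\ep\Phi\in\cO_\ep,\qquad\Pi\,\iota_\ep\Phi=\Phi,\qquad\|\iota_\ep\Phi\|\le C\ep^{-a}\|\Phi\| .
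\end{equation}
Here $a$ is any number exceeding the real parts of the dimensions occurring in $\Phi$. We can always take $a<A$.

\subsection{Correlations with other observables}

\begin{propo}\label{pY}
Let $X\in\cO_\ep$ with $\Pi X=0$, let $\sigma\in\cS_K$ with $r(\sigma)\ge1$, and let $Y$ be supported in $D\setminus\overline{B_1}$. Then $|\E_\sigma[XY]|\le C\ep^A\|X\|\|Y\|$.
\end{propo}

\begin{proof}
Assume $\|X\|=1$. For any state $\sigma$, let $Q(\sigma)$ be the supremum of $|\E_\sigma[XY]|$ over $Y$ supported in $D\setminus\overline{B_1}$ with $\|Y\|\le1$. Given what an exploration has revealed, $Y$ is an observable of the same kind for the new state. Hence $Q(\sigma)\le\E_\sigma[Q(\sigma')]$ for every exploration that avoids $B_\ep$.

Let $\delta>0$, to be fixed later. Consider the states with domain $\D$, at most $K-1$ chords and $\gap\ge\delta$. For these, apply Lemma \ref{lfirst}(i) with $U=B_{1/2}$ and $V=B_v$. The probability of $E$ is continuous in the angles by (P3), and it decreases to $0$ as $v\uparrow1$. By Dini's theorem we can choose $v$ so that it is at most $\delta$ for all these states. By the growth theorem for univalent functions, choose $r_0\le1$ such that $f(B_v)\subset B_1$ whenever $f'(0)\le r_0$. Define
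\[
 M=\sup\{r(\sigma)^AQ(\sigma):\ \sigma\in\cS_K,\ r(\sigma)\le r_0\},
\]
which is finite because $Q\le1$.

Let $\sigma\in\cS_K$ with $8\ep<r(\sigma)\le r_0$. If it has $K$ chords, grow them until $\zeta$. Then apply Lemma \ref{lgrow}(b). Stop earlier if $r$ reaches $8\ep$, and call the result $\sigma'$. Since $A<x_K$, Lemma \ref{lgrow} gives
\[
 \E_\sigma[r(\sigma')^{-A}]\le C\,r(\sigma)^{-A},\qquad
 \E_\sigma[r(\sigma')^{-A};\ r(\sigma')>8\ep,\ \gap(\sigma')<\delta]\le C\delta\,r(\sigma)^{-A},
\]
with $C$ independent of $\delta$ and $r_0$. We bound $r(\sigma')^AQ(\sigma')$ in three cases.
\begin{itemize}
\item If $r(\sigma')=8\ep$, it is at most $(8\ep)^A$.
\item If $r(\sigma')>8\ep$ and $\gap(\sigma')<\delta$, it is at most $M$.
\item Otherwise $\sigma'\in\cS_{K-1}$ and $\gap(\sigma')\ge\delta$. Let $f$ be the uniformizing map of $\sigma'$, and apply Lemma \ref{lfirst} with $U=f(B_{1/2})$ and $V=f(B_v)$. The conformal radius is at most halved. Off $E$, the observable $Y$ has been revealed, since $V\subset B_1$, and \eqref{one} applies with $\Pi X=0$. On $E$, which has probability at most $\delta$, the new state lies in $\cS_K$ except with probability $\eta$. Letting $\eta\to0$, we get the bound $C\ep^A+2^A\delta M$.
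\end{itemize}
Altogether $r(\sigma)^AQ(\sigma)\le C\ep^A+C\delta M$, and this is trivially true if $r(\sigma)\le8\ep$. Fix $\delta$ with $C\delta\le1/2$. Then $M\le C\ep^A$.

If $r(\sigma)\ge1$ and $4\ep\le r_0$, run the radial exploration until $r=r_0$ to get $Q(\sigma)\le Mr_0^{-A}$. For larger $\ep$ the proposition is trivial.
\end{proof}

By scaling, the bound becomes $C(\ep/R)^A\|X\|\|Y\|$ if $B_R\subset D$ and $Y$ is supported outside $\overline{B_R}$. Apply it to $\iota_\ep\Phi-\iota_{\ep'}\Phi$ with $\ep/2\le\ep'\le\ep$. By \eqref{iota} with $a<A$, the limit
\[
 \langle\Phi\,Y\rangle_\sigma=\lim_{\ep\to0}\E_\sigma[(\iota_\ep\Phi)\,Y]
\]
exists. It is bounded by a constant times $\|\Phi\|\|Y\|$, and it equals $\Phi(\sigma)$ for $Y=1$ by \eqref{one}.

If $X\in\cO_\ep$ and $\Phi=\Pi X$, then $\|\iota_{2^{-m}\ep}\Phi\|\le C2^{ma}\|X\|$ for $m\geq0$. Apply Proposition \ref{pY} to $X-\iota_\ep\Phi$ and to each $\iota_{2^{-m}\ep}\Phi-\iota_{2^{-m-1}\ep}\Phi$, and sum. This proves \eqref{main} for $\sigma\in\cS_K$, with $\Pi_A=\Pi$.

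\section{The spectrum}\label{sspec}

\subsection{Transformation properties}

We begin with a remark. Let $k\le K$, and consider the fields $\Phi\in\cE$ that vanish on all states in $\cS_k$ whose domain lies in a given disc $B_R$. They form a space stable under $\Phi\mapsto\Phi(\lambda\,\cdot)$ for $0<\lambda\le1$. Being finite-dimensional, it is stable under all dilations. So these fields vanish on all bounded states in $\cS_k$, and by continuity on all of $\cS_k$. In particular, evaluation at finitely many states with arbitrarily small domains determines an element of $\cE$.

\begin{lemma}\label{lrho}
For each germ $g$ of a conformal map fixing $0$, there is a linear map $\rho(g)$ on $\cE$ such that $(\rho(g)\Phi)(\sigma)=\Phi(g\sigma)$ whenever $g$ is univalent on $D$. We have $\rho(g_1\circ g_2)=\rho(g_2)\rho(g_1)$, and $\rho$ is continuous for uniform convergence on a neighbourhood of $0$. For $X\in\cO_\ep$ and $\ep$ small,
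\begin{equation}\label{cov}
 \Pi(X\circ g)=\rho(g)\,\Pi X+O(\ep^A\|X\|).
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be univalent on $D$. For $X\in\cO_\ep$ with $\ep$ small, conformal invariance gives $F_{X\circ g}(\sigma)=F_X(g\sigma)$. So by \eqref{one},
\[
 (\Pi(X\circ g))(\sigma)=(\Pi X)(g\sigma)+O(\ep^A\|X\|).
\]
Take $X=\iota_\ep\Phi$. By \eqref{iota}, $(\Pi(X\circ g))(\sigma)\to\Phi(g\sigma)$ for every such $\sigma$. By the remark above, $\Pi(X\circ g)$ converges in $\cE$, and we call its limit $\rho(g)\Phi$. The other assertions follow by evaluating at finitely many small states, using the continuity of fields.
\end{proof}

For $m\ge1$ and $w\in\C$, let $g_{m,w}$ be the time-one flow of $wz^{m+1}\p_z$. Then $w\mapsto\rho(g_{m,w})$ is a continuous representation of $(\C,+)$, so it equals $\exp(wL_m+\bar w\bar L_m)$ for two matrices $L_m,\bar L_m$. We have $g_{m,w}(\lambda z)=\lambda g_{m,w\lambda^m}(z)$. This shows that $L_m$ lowers the weight by $(m,0)$ and $\bar L_m$ lowers it by $(0,m)$. It also shows that both commute with the nilpotent part of $H$. They vanish for large $m$.

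Let $g(z)=z+b_2z^2+\cdots$. The path $u\mapsto g(uz)/u$, $0\le u\le1$, joins the identity to $g$. It is the flow of a vector field $\sum_{m\ge1}u^{m-1}c_mz^{m+1}\p_z$, holomorphic near $0$. Here $c_m$ is a polynomial in the $b_n$, homogeneous of degree $m$ when $\deg b_n=n-1$. Approximate this flow by compositions of the $g_{m,w}$, using the Lie--Trotter formula. By continuity, $\rho(g)$ is the time-ordered exponential of $\sum_mu^{m-1}(c_mL_m+\bar c_m\bar L_m)$. This exponential is a finite sum, and we obtain:
\begin{equation}\label{poly}
\begin{minipage}{0.85\textwidth}
the part of $\rho(g)$ that lowers the weight by $(m,\bar m)$ is a polynomial in the $b_n$ and $\bar b_n$, homogeneous of bidegree $(m,\bar m)$.
\end{minipage}
\end{equation}
Moreover, a vector killed by all the $L_m$ and $\bar L_m$ is fixed by every $\rho(g)$ with $g'(0)=1$. If it is also an eigenvector of the dilations and rotations, it is primary. Since the $L_m$ and $\bar L_m$ lower the dimension, every non-zero subquotient of $\cE$ under $\rho$ contains a non-zero primary vector.

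\subsection{Fields are determined by their one-point functions}

\begin{propo}\label{puc}
If $\Phi\in\cE$ vanishes on all states without chords, then $\Phi=0$.
\end{propo}

\begin{proof}
For $1\le k\le K+1$, let $\cN_k$ be the space of fields vanishing on $\cS_{k-1}$. It is invariant under $\rho$, by the remark before Lemma \ref{lrho}. Since $\cN_{K+1}=0$, it suffices to show that $\cN_k=\cN_{k+1}$ for $k\le K$.

Suppose not, and choose $\Phi\in\cN_k$ whose class in $\cN_k/\cN_{k+1}$ is a non-zero primary vector, of dimension $\Delta$ and spin $s$. Then there is a pairing $\beta$ with $k$ links for which
\[
 \Phi(\sigma)=r^{-\Delta}\varphi(\theta),
\]
where $\varphi$ is bounded, continuous and not identically zero. It satisfies $\varphi(\theta_1+u,\dots,\theta_N+u)=e^{-isu}\varphi(\theta)$. Put $\psi=\varphi/G$.

\smallskip\noindent
{\em Step 1: $\psi$ is real-analytic up to the walls of the chamber.} Since $\Phi(\sigma_\zeta)=0$, equations \eqref{mart} and \eqref{girs} give
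\[
 \E^*[\psi(\theta_t)]=e^{-(\Delta-x_k)t}\,\psi(\theta_0).
\]
Under \eqref{dyson}, the mean angle is a Brownian motion independent of the relative positions. So the restriction $\psi_0$ of $\psi$ to the simplex $\{\sum_j\theta_j=0\}$ is an eigenfunction of the semigroup of the relative motion. This semigroup is symmetric for $d\mu=\prod s_{il}^{8/\kappa}d\theta$. The bound on $Z$ shows that $\psi_0\in L^1(\mu)$.

The semigroup is diagonalized by the Jack polynomials in $e^{i\theta_1},\dots,e^{i\theta_N}$, and each eigenvalue has finite multiplicity on the simplex \cite[Chapter VI]{Ma}, \cite{Ca}. These polynomials span a dense subspace of the continuous functions on the closed simplex, by the Stone--Weierstrass theorem. By symmetry, $\psi_0$ is orthogonal to all but finitely many of them. Hence it is a finite combination of them, and $\psi$ is real-analytic up to the walls.

\smallskip\noindent
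{\em Step 2: $\psi$ does not vanish identically on a wall.} Choose $j$ with $\{j,j+1\}\in\beta$, and put $u=\theta_{j+1}-\theta_j$. Near a point of the wall $u=0$ where the other angles are distinct,
\[
 N\cA^*=\kappa\,\p_u^2+(8/u)\,\p_u+\cdots,
\]
where the omitted terms do not lower the order of vanishing in $u$ by more than one. Suppose that $\psi=u^m(\psi_1+O(u))$, with $m\ge1$ and $\psi_1\not\equiv0$. Then $N\cA^*\psi$ has the leading term $m(\kappa(m-1)+8)u^{m-2}\psi_1$. This is impossible for an eigenfunction. So there is a point $\theta^\circ$ with $\theta_j^\circ=\theta_{j+1}^\circ$, all other angles distinct, and $\psi(\theta^\circ)\ne0$. We normalize $\psi(\theta^\circ)=1$.

\smallskip\noindent
{\em Step 3: creating a chord.} Let $\sigma_0$ be the state in $\D$ obtained from $(\theta^\circ,\beta)$ by deleting the points $j,j+1$ and their link. It has $k-1$ chords. Apply Lemma \ref{lfirst}(ii) to $\sigma_0$, with $y=e^{i\theta_j^\circ}$ and $d$ small, and let $E'$ be the event that $\sigma'$ has exactly $k$ chords. We claim that
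\begin{equation}\label{zero}
 \E_{\sigma_0}[\Phi(\sigma');E']\longrightarrow0\qquad(\eta\to0).
\end{equation}
To see this, choose $X\in\cO_{1/8}$ with $|F_X-\Phi|\le\delta$ on $\cS_K\cap\{r\ge1/2\}$. Since $\Phi$ vanishes on $\cS_{k-1}$, \eqref{mart} bounds the modulus of the left side of \eqref{zero} by $2\delta+\eta\|X\|$. As $\delta$ is arbitrary, the claim follows.

On $E'$, exactly one crossing has been revealed. Its two ends are adjacent marked points, linked in the exterior, so $\sigma'$ has pairing $\beta$. The domain of $\sigma'$ agrees with $\D$ outside the $d$-neighbourhood of $y$. Hence $r(\sigma')\to1$ and $\theta'\to\theta^\circ$ as $d\to0$, uniformly in the outcome. For a fixed small $d$, we therefore have
\[
 \operatorname{Re}\Phi(\sigma')=G(\theta')\operatorname{Re}\big(r(\sigma')^{-\Delta}\psi(\theta')\big)\ge\tfrac12G(\theta')\qquad\text{on }E'.
\]

Crossings exist with positive probability, and they are finite in number. The revealed crossing bounds, with an arc of $\p U$, a pocket. The boundary arc between the two new marked points has harmonic measure at least the probability that a Brownian motion from $0$ leaves the union of $U$ and the pocket through the crossing. This lower bound is positive and depends only on the crossing. So on $E'$, $G(\theta')$ is bounded below by a positive random variable independent of $\eta$. Since $P_{\sigma_0}(E\setminus E')<\eta$, this contradicts \eqref{zero}.
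\end{proof}

\subsection{The primary fields}

\begin{propo}\label{pprim}
Let $\mathcal P$ be the space of vectors of a given weight that are killed by all the $L_m$ and $\bar L_m$. If $\mathcal P\ne0$, then the weight is $(h_j,h_j)$ for some $j$, and $\mathcal P$ is spanned by a primary field $\Phi_j$ with $\Phi_j(D)=r^{-2h_j}$.
\end{propo}

\begin{proof}
Let $\Phi\in\mathcal P$ be an eigenvector of $H$, with eigenvalue $\Delta$. It is primary, so $\Phi(D)=r^{-\Delta}\Phi(\D)$. By Proposition \ref{puc}, $\Phi(\D)\ne0$, and $\Phi$ is unique up to a factor. As $\D$ is rotation invariant, the spin is zero.

On $\cS_1$ we thus have $\Phi=r^{-\Delta}\varphi(\vartheta)$, where $\varphi$ is bounded, $\varphi(\vartheta)=\varphi(2\pi-\vartheta)$ and $\varphi(0)=\Phi(\D)$. Let $P_t$ be the semigroup of \eqref{ssw}. By (P4) and \eqref{mart}, $P_t\varphi=e^{-\Delta t}\varphi$ everywhere. The semigroup has a transition density, and it is self-adjoint for the finite measure $\sin(\vartheta/2)^{2-8/\kappa}d\vartheta$. Since $\varphi(0)\neq0$, the function $\varphi$ is non-zero in $L^2$.

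In the variable $u=\cos(\vartheta/2)$, the generator is
\[
 \frac\kappa8\big((1-u^2)\p_u^2-u\p_u\big)-\frac{\kappa-4}4\,u\p_u .
\]
Its eigenfunctions are Gegenbauer polynomials, and they form a complete system. The one of degree $m$ has parity $(-1)^m$ and eigenvalue $-(\kappa m^2/8+(\kappa-4)m/4)$. Since $\varphi$ is even in $u$, we have $m=2j$, which gives $\Delta=2h_j$.

If $\dim\mathcal P>1$, there is $\Psi\in\mathcal P$ with $H\Psi=\Delta\Psi+\Phi$. Then $\Psi=r^{-\Delta}(\psi(\vartheta)-\varphi(\vartheta)\log r)$ on $\cS_1$, for a bounded $\psi$. Equation \eqref{mart} gives $P_t\psi=e^{-\Delta t}(\psi-t\varphi)$, which is impossible for a self-adjoint semigroup.
\end{proof}

\subsection{Proof of Theorems \ref{t1} and \ref{t2}}

Let $\Phi\ne0$ have weight $(h,\bar h)$. Apply the $L_m$ and $\bar L_m$ repeatedly, for as long as the result is non-zero. By Proposition \ref{pprim}, we end at a non-zero multiple of some $\Phi_j$. Hence
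\begin{equation}\label{wts}
 (h,\bar h)=(h_j+m,\,h_j+\bar m),\qquad m,\bar m\in\{0,1,2,\dots\},\quad\text{for some $j$ such that $\Phi_j$ exists.}
\end{equation}
So all dimensions lie in $\Sigma$, and any $A\notin\Sigma$ with $0<A<x_K$ was admissible in Section \ref{sexp}.

If $K'>K$, restriction from $\cS_{K'}$ to $\cS_K$ intertwines the semigroups, and hence the projections. It maps the space $\cE$ for $K'$ onto that for $K$, and it is injective by Proposition \ref{puc}. Since $x_K\to\infty$, we obtain for every $A\notin\Sigma$ a space $\cF_{<A}$ of functions on all states. These spaces increase with $A$, and $\cF$ is their union. The forms $\langle\Phi\,Y\rangle_\sigma$ do not depend on $K$ or $A$, by \eqref{main} and \eqref{iota}. This proves Theorem \ref{t1}.

Write the uniformizing map of $D$ as $f=rg$. Then $\Phi(D)=(\rho(g)e^{-H\log r}\Phi)(\D)$. So Theorem \ref{t2}(a) follows from \eqref{poly} and Proposition \ref{puc}.

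The first statement of (b) is Proposition \ref{pprim}. For each existing $\Phi_j$, choose a linear form $\ell_j$ with $\ell_j(\Phi_j)=1$ that vanishes on the other weight spaces. To $\Phi\in\cF_{h,\bar h}$ associate the functions $g\mapsto\ell_j(\rho(g)\Phi)$, defined on germs with $g'(0)=1$. By \eqref{poly} they are polynomials of bidegree $(h-h_j,\bar h-h_j)$. Such polynomials form a space of dimension $\mathsf p(h-h_j)\mathsf p(\bar h-h_j)$. If $\Phi\ne0$, they do not all vanish, because the span of the $\rho(g)\Phi$ is invariant under the $L_m$ and $\bar L_m$ and so contains some $\Phi_j$. This proves (b).

Let $\kappa$ be irrational, so that $h_j-h_i\notin\Z$ for $i\ne j$. Let $H_0$ be the nilpotent part of $H$. If $H_0\ne0$, its range is invariant under the $L_m$ and $\bar L_m$. So $\Phi_j=H_0\Psi$ for some $j$ and some $\Psi$ of weight $(h_j,h_j)$. By \eqref{wts}, all the $L_m$ and $\bar L_m$ kill $\Psi$. Then $\Psi$ is a multiple of $\Phi_j$ and $H_0\Psi=0$, a contradiction. So there are no logarithms. The existence statement in (c) is contained in Proposition \ref{pocc} below. \qed

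\section{The energy and the stress-energy tensor}\label{socc}

\subsection{Occurrence of the primaries}

For a loop $\gamma\subset\D$ surrounding $0$, define $s(\gamma)>0$ by requiring that the annulus between $\gamma$ and $\p\D$ be conformally equivalent to $\{e^{-s}<|z|<1\}$. Let $\gamma_1,\gamma_2,\dots$ be the successive loops surrounding $0$ under $P_\D$. Let $\kappa<4$, $\chi=4/\kappa-1$ and $\omega^2=\chi^2-8\lambda/\kappa$. Ang, Remy and Sun \cite{ARS} proved that, for $\lambda>0$,
\begin{equation}\label{ars}
 \E_\D\big[e^{-\lambda s(\gamma_i)}\big]=\frac{\chi}{\sin(\pi\kappa\chi/4)}\ \frac{\sin(\pi\kappa\omega/4)}{\omega}\ \Big(\frac{\cos\pi\chi}{\cos\pi\omega}\Big)^i .
\end{equation}

\begin{propo}\label{pocc}
Let $\kappa<4$ and $j\ge1$. If $(2j+1)\kappa/4\notin\Z$ and $h_j-h_i\notin\Z$ for $0\le i<j$, then $\Phi_j$ exists. This applies to $j=1$ for all $\kappa<4$, and to all $j$ for irrational $\kappa$.
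\end{propo}

\begin{proof}
Let $w\ge0$ be smooth, compactly supported and non-zero, and put
\[
 n(t)=\E_\D\sum_iw(s(\gamma_i)-t).
\]
Summing \eqref{ars} over $i$ gives, for $\lambda>0$,
\begin{equation}\label{lap}
 \int e^{-\lambda t}n(t)\,dt={\rm const}\cdot\frac{\sin(\pi\kappa\omega/4)}{\omega\,(\cos\pi\omega-\cos\pi\chi)}\int e^{\lambda u}w(u)\,du .
\end{equation}
The right side is meromorphic in $\lambda$. The value $\omega=2j-\chi$ corresponds to $\lambda=-2h_j$. It is a pole, because $\sin(\pi(2j+1)\kappa/4)\ne0$.

We now express $n(t)$ through local observables. Let $\ep=e^{-t}$ be small. The loops that contribute are of the form $\ep\gamma$, where $\gamma$ lies in a fixed disc and its logarithmic capacity ${\rm cap}\,\gamma$ lies in a fixed compact subset of $(0,\infty)$. The number $s(\ep\gamma)$ is the minimal Green energy of $\ep\gamma$ in $\D$. That is,
\[
 s(\ep\gamma)=t+\min_\mu\Big[\iint\log\frac1{|z-z'|}\,d\mu(z)\,d\mu(z')-\sum_{m\ge1}\frac{\ep^{2m}}m\Big|\int z^m d\mu\Big|^2\Big],
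\]
where $\mu$ runs over signed measures of total mass $1$ on $\gamma$. The series is a bounded perturbation of the logarithmic energy, analytic in $\ep^2$, uniformly in $\gamma$. So the minimum is $-\log{\rm cap}\,\gamma$ plus a power series in $\ep^2$ with uniform bounds. Taylor's formula gives, for any $M$,
\begin{equation}\label{tay}
 n(t)=\sum_{m<M}\ep^{2m}\,\E_\D[X^{(m)}_\ep]+O(\ep^{2M}).
\end{equation}
Here each $X^{(m)}$ is a function of the loops in a fixed disc, with $|X^{(m)}|\le C\nu$, and $\nu$ is the number of loops around $0$ with capacity in a fixed compact interval.

From one loop around $0$ to the next, the logarithm of the capacity drops by at least the logarithmic modulus of the annulus between them. By nesting, these moduli are independent copies of $s(\gamma_1)>0$. So $\nu_\ep$ has exponential tails under $P_\D$, uniformly in $\ep$. This justifies the remainder in \eqref{tay}.

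Suppose that $\Phi_j$ does not exist, and take $A>2h_j$ and $2M>A$. Only fields of spin zero can be non-zero at $\D$. By \eqref{wts}, their dimensions have the form $2h_i+2m$ with $i\ne j$. None of these numbers equals $2h_j$. So there is a polynomial $\mathsf Q$ with $\mathsf Q(e^{-2h_j})\ne0$ having the following property, in which $\mathsf T$ is the shift $t\mapsto t+1$. For every observable $X$ supported in the fixed disc, and every $m<M$,
\[
 \mathsf Q(\mathsf T)\big(e^{-2mt}\,\E_\D[X_{e^{-t}}]\big)=O(\|X\|e^{-At}).
\]
Indeed, by \eqref{one} it suffices that $\mathsf Q$ vanish to high enough order at finitely many points $e^{-2h_i-2m'}$ with $i\ne j$.

At a given $t$, apply this to $X^{(m)}1_{\nu\le t^2}$. The truncation costs $O(e^{-c_1t^2})$ for some $c_1>0$. By \eqref{tay}, $\mathsf Q(\mathsf T)n(t)=O(t^2e^{-At})$. Also $n(t)=0$ for very negative $t$. Hence $\mathsf Q(e^\lambda)$ times \eqref{lap} is holomorphic for $\operatorname{Re}\lambda>-A$. This contradicts the pole at $-2h_j$.
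\end{proof}

\subsection{Proof of Theorem \ref{t3}}

The fields of weight $(0,0)$ are the constants, and all other fields have positive dimension. Let $c_0(\Phi)$ be the constant component of $\Phi$. Letting $r\to\infty$ in \eqref{one} gives $c_0(\Pi X)=\E_\C[X]$.

Let $g$ be a M\"obius map fixing $0$. Then $\E_\C[X\circ g]=\E_\C[X]$. By \eqref{cov} with $X=\iota_\ep\Phi$, we get $c_0\circ\rho(g)=c_0$, and hence $c_0\circ L_1=0$. A field of weight $(1,0)$ is therefore killed by all the $L_m$ and $\bar L_m$. By Proposition \ref{pprim}, $\cF_{1,0}=0$. Likewise $\cF_{0,1}=0$.

\smallskip
(a) Here $h_1<1$, so $\cF_{h_1,h_1}$ is killed by all the $L_m$ and $\bar L_m$. By Propositions \ref{pprim} and \ref{pocc}, it is spanned by $\Phi_1$. Choose $A\notin\Sigma$ with $\kappa-2<A<\min(\kappa-1,2)$. Then $\cF_{<A}$ is spanned by $1$ and $\Phi_1$. For $X\in\cO_1$, \eqref{one} reads
\[
 \E_D[X_\ep]-\E_\C[X_\ep]=\ell(X)\,(\ep/r)^{\kappa-2}+O\big(\|X\|(\ep/r)^A\big).
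\]
The bounded linear form $\ell$ is non-zero, because $\Pi$ is onto. Take the supremum over indicator functions $X$.

\smallskip
(b) A field of weight $(2,0)$ is killed by all the $L_m$ and $\bar L_m$, except possibly $L_2$, which maps it to a constant. By Proposition \ref{pprim}, this constant determines the field. So $\dim\cF_{2,0}\le1$.

Suppose that $\cF_{2,0}=0$. Then $\cF_{0,2}=0$ by complex conjugation, so $c_0\circ\rho(g_{2,1})=c_0$. Take $A>2$. By \eqref{cov} and the scale invariance of $P_\C$, for $X\in\cO_{1/4}$ and small $u>0$,
\[
 |\E_\C[X\circ g_{2,u}]-\E_\C[X]|\le Cu^{A/2}\|X\| .
\]
Let $X\in\cO_{1/8}$. Apply this with $u=1/n$ to each $X\circ g_{2,i/n}$, $0\le i<n$, and let $n\to\infty$. We obtain $\E_\C[X\circ g_{2,1}]=\E_\C[X]$. In particular, a thin annulus around $\{|z|=1/16\}$ and its preimage under $g_{2,1}$ contain the same expected number of non-contractible loops.

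However, the intensity measure of the loops under $P_\C$ is a multiple of the SLE$_\kappa$ loop measure \cite{ACSW2}. For that measure, as the annulus gets thinner, the ratio of the mass for the preimage to the mass for the annulus tends to $e^{cI/24}$, where $I$ is the Loewner energy of the preimage of the circle \cite{CW}. We have $c>0$, and $I>0$ because the preimage is not a circle. This is a contradiction, so $\cF_{2,0}$ is spanned by a field $T\ne0$.

For $g'(0)=1$, \eqref{poly} shows that $\rho(g)T-T$ is a constant, linear in $b_3$ and $b_2^2$. It vanishes for M\"obius maps, since $L_1T=0$, and it does not vanish identically. So it is a non-zero multiple of $b_3-b_2^2=\{g,0\}/6$. Normalizing $T$ and including dilations and rotations gives the transformation law.

Finally, the integral over $\vartheta$ selects the fields of spin $2$ in \eqref{main}. By \eqref{wts}, all their weights other than $(2,0)$ have dimension greater than $2$. The limit follows, with $t(X)T$ the component of $\Pi X$ in $\cF_{2,0}$. \qed

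\subsection{Proof of Corollary \ref{cor}}

The observables $O^i_\ep$ exist by \eqref{iota}. Apply \eqref{main} at the point $z_i$, with the product of the other factors as $Y$. Replace $O^i_\ep$ by any observable supported in $B_{C\ep}$, with norm $O(\ep^{-a_i})$ and with projection $\Psi_i+O(\ep^{A-a_i})$. The expectation changes by $O(\ep^{A-\sum_la_l})$.

Replacing the factors one at a time by the $O^i_{\ep'}$, with $\ep/2\le\ep'\le\ep$, proves convergence. The same comparison proves independence of the choices. Under a conformal map $g$ on $D$, the $i$th factor is composed with $g_i(z)=g(z_i+z)-g(z_i)$. By \eqref{cov}, this replaces $\Psi_i$ by $\rho(g_i)\Psi_i$ in the limit, which is the covariance. \qed

\section{Discussion}\label{sdisc}

\subsection{CFT interpretation}

The spectrum predicted for the $O(n)$ model \cite{DSZ} has two parts. One consists of the diagonal degenerate fields with weights \eqref{hj}. The other consists of fields at which loop strands end, such as those with the arm exponents $x_k$. Theorem \ref{t2} says that local observables generate only the first part. The exponents $x_k$ enter the proof in Proposition \ref{pqc}, as bounds on the essential spectrum, and Proposition \ref{puc} removes the corresponding fields from the discrete spectrum.

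The reason is visible in Step 3 of the latter proof. A local observable cannot tell a strand of a chord from a strand of a large loop. A field that responded to chords would therefore also respond to the loops of an ensemble without chords.

This explains why the notion of support matters. The probability that a loop of macroscopic size meets $B_\ep$ has exponent $x_1=1-\kappa/8$, which is not in $\Sigma$. That event is supported in $\overline{B_\ep}$ in the sense of \cite{Do}, but it is not local in our sense.

\subsection{Some open questions}

Theorem \ref{t2}(b) only bounds the multiplicities of descendants. We expect that for irrational $\kappa$ the space $\cF$ is exactly the sum over $j$ of the products of two irreducible Virasoro modules of weight $h_j$. A proof would require the raising operators $L_{-m}$, which we have not constructed. Likewise, the factor $c$ in Theorem \ref{t3}(b) is a choice of normalization; in this paper the central charge is seen through the weights \eqref{hj}.

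For rational $\kappa$, we have not excluded logarithms, and Proposition \ref{pocc} does not decide the occurrence of every $\Phi_j$. Our expansions are asymptotic, and we do not know whether they converge. Finally, Lemma \ref{lfirst} uses the fact that the loops are simple and disjoint, so the range $4<\kappa<8$ needs a further argument.

\begin{thebibliography}{99}
\small
\bibitem{ABK} D. Adame-Carrillo, D. Behzad and K. Kyt\"ol\"a, Fock space of local fields of the discrete GFF and its scaling limit bosonic CFT, preprint (2024).
\bibitem{AMY} V. Ambrosio, J. Miller and Y. Yuan, Multiple SLE$_\kappa$ from CLE$_\kappa$, arXiv:2503.08958.
\bibitem{ACSW1} M. Ang, G. Cai, X. Sun and B. Wu, Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond, arXiv:2107.01788.
\bibitem{ACSW2} M. Ang, G. Cai, X. Sun and B. Wu, SLE loop measure and Liouville quantum gravity, preprint (2024).
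\bibitem{ARS} M. Ang, G. Remy and X. Sun, The moduli of annuli in random conformal geometry, preprint (2022).
\bibitem{BB} M. Bauer and D. Bernard, SLE martingales and the Virasoro algebra, Phys. Lett. B 557 (2003).
\bibitem{BJ} G. Baverez and A. Jego, The CFT of SLE loop measures and the Kontsevich--Suhov conjecture, preprint (2024).
\bibitem{BPZ} A. A. Belavin, A. M. Polyakov and A. B. Zamolodchikov, Infinite conformal symmetry in two-dimensional quantum field theory, Nucl. Phys. B 241 (1984).
\bibitem{CJSW} G. Cai, S. Jin, X. Sun and B. Wu, Correlation functions of 2D critical models via a KPZ relation for conformal blocks, arXiv:2611.32485.
\bibitem{Ca} J. Cardy, Stochastic Loewner evolution and Dyson's circular ensembles, J. Phys. A 36 (2003).
\bibitem{CW} M. Carfagnini and Y. Wang, Onsager--Machlup functional for SLE$_\kappa$ loop measures, Commun. Math. Phys. 405 (2024).
\bibitem{DSZ} P. Di Francesco, H. Saleur and J.-B. Zuber, Relations between the Coulomb gas picture and conformal invariance of two-dimensional critical models, J. Stat. Phys. 49 (1987).
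\bibitem{Do} B. Doyon, Conformal loop ensembles and the stress-energy tensor, Lett. Math. Phys. 103 (2013).
\bibitem{DRC} B. Doyon, V. Riva and J. Cardy, Identification of the stress-energy tensor through conformal restriction in SLE and related processes, Commun. Math. Phys. 268 (2006).
\bibitem{Du} J. Dub\'edat, Commutation relations for Schramm--Loewner evolutions, Comm. Pure Appl. Math. 60 (2007).
\bibitem{HL} V. O. Healey and G. F. Lawler, $N$-sided radial Schramm--Loewner evolution, Probab. Theory Relat. Fields 181 (2021).
\bibitem{HKV} C. Hongler, K. Kyt\"ol\"a and F. Viklund, Conformal field theory at the lattice level: discrete complex analysis and Virasoro structure, Commun. Math. Phys. 395 (2022).
\bibitem{JSW} S. Jin, X. Sun and B. Wu, Disk 2-point functions for conformal loop ensemble: a derivation from the SLE loop CFT, arXiv:2611.27767.
\bibitem{KW} A. Kemppainen and W. Werner, The nested simple conformal loop ensembles in the Riemann sphere, Probab. Theory Relat. Fields 165 (2016).
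\bibitem{LWZ} H. Liu, B. Wu and Z. Zhuang, Mixing rate exponent of planar Fortuin--Kasteleyn percolation, preprint (2025).
\bibitem{Ma} I. G. Macdonald, {\em Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press (1995).
\bibitem{MWW} J. Miller, S. S. Watson and D. B. Wilson, The conformal loop ensemble nesting field, Probab. Theory Relat. Fields 163 (2015).
\bibitem{Ni} B. Nienhuis, Exact critical point and critical exponents of $O(n)$ models in two dimensions, Phys. Rev. Lett. 49 (1982).
\bibitem{Nu} R. D. Nussbaum, The radius of the essential spectrum, Duke Math. J. 37 (1970).
\bibitem{PW} E. Peltola and H. Wu, Global and local multiple SLEs for $\kappa\le4$ and connection probabilities for level lines of GFF, Commun. Math. Phys. 366 (2019).
\bibitem{SSW} O. Schramm, S. Sheffield and D. B. Wilson, Conformal radii for conformal loop ensembles, Commun. Math. Phys. 288 (2009).
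\bibitem{Sh} S. Sheffield, Exploration trees and conformal loop ensembles, Duke Math. J. 147 (2009).
\bibitem{SW} S. Sheffield and W. Werner, Conformal loop ensembles: the Markovian characterization and the loop-soup construction, Ann. of Math. 176 (2012).
\bibitem{WW} W. Werner and H. Wu, On conformally invariant CLE explorations, Commun. Math. Phys. 320 (2013).
\end{thebibliography}

\end{document}
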